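\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\gd}{gd}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Fields of moduli and the exponent]{Fields of moduli of three-point $G$-covers with $p$-Sylow of bounded exponent}
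\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any finite group, and let $K$ be the field of moduli of a three-point $G$-Galois cover of $\PP^1$. We prove that the upper ramification jumps of $K/\QQ$ above $p$ are bounded in terms of the \emph{exponent} $p^n$ of a $p$-Sylow subgroup $P$ of $G$ alone, and that the best such bound is at least $2n-1$. If $P$ has nilpotency class $c$, the jumps are at most $n-1+c/(p-1)$, which is optimal for $c<p$. More generally, we find the optimal bound in terms of the length of the dimension series of $P$. This extends a theorem of Obus, in which $P$ is cyclic and $G$ is $p$-solvable.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
A \emph{three-point $G$-cover} is a connected Galois cover $f:Y\to\PP^1_{\CC}$, branched at $0$, $1$ and $\infty$, whose Galois group is identified with $G$. Such covers descend to $\ol\QQ$, so $\Gal(\ol\QQ/\QQ)$ permutes their isomorphism classes. The fixed field $K$ of the stabilizer of $f$ is its \emph{field of moduli}. We study how far the group $G$ controls the wild ramification of a prime $p$ in $K$.

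We measure this ramification by the \emph{conductor} $h_p(f)$, the largest jump above $p$ in the upper ramification filtration of the Galois closure of $K/\QQ$. We set $h_p(f)=0$ if $p$ is at most tamely ramified. For $u>0$, the $u$th ramification groups above $p$ thus vanish exactly when $u>h_p(f)$.

\subsection{Main results}
Let $P$ be a $p$-Sylow subgroup of $G$. The two smallest cases are due to Beckmann and Wewers.

\begin{theorem}[\cite{Be}, \cite{We}]\label{TBW}
If $P$ is trivial, then $p$ is unramified in $K$. If $|P|=p$, then $h_p(f)=0$.
\end{theorem}

For larger cyclic groups, Obus proved the following.

\begin{theorem}[{\cite[Theorem 1.3]{Ob1}}]\label{TObus}
If $P$ is cyclic of order $p^n>1$ and $G$ is $p$-solvable, then $h_p(f)<n$.
\end{theorem}

In \cite{Ob2} he reached the same conclusion without $p$-solvability when $|N_G(P)/Z_G(P)|=2$ and at least one branching index (two, if $p=3$) is prime to $p$.

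Our main result assumes nothing about the structure of $G$ or $P$, and it replaces the order of $P$ by its exponent.

\begin{theorem}\label{Tmain}
For every prime $p$ and every $n\ge1$ there is a constant $B(p,n)$ such that $h_p(f)\le B(p,n)$ for all three-point $G$-covers $f$ for which $P$ has exponent dividing $p^n$. Any such constant is at least $2n-1$.
\end{theorem}

With more information about $P$ we obtain optimal bounds. Write $\gamma_i(P)$ for the lower central series. For $P\neq1$, let $N(P)$ be the largest of the numbers $ip^l$ such that $\gamma_i(P)$ has an element of order greater than $p^l$. This is the length of the dimension series of $P$ in characteristic $p$. Put
\[
\beta(N)=\min_{k\in\ZZ_{\ge0}}\Big(k+\frac{N}{p^k(p-1)}\Big).
\]

\begin{theorem}\label{Tsharp}
If $N(P)\le N$, then $h_p(f)\le\beta(N)$. For every $p$ and every $N\ge1$, equality holds for some such cover.
\end{theorem}

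\begin{corollary}\label{Cclass}
Let $n,c\ge1$. If $P$ has exponent dividing $p^n$ and nilpotency class at most $c$, then
\[
h_p(f)\le n-1+\frac{c}{p-1}.
\]
This bound is attained whenever $c\le p-1$. Hence the $n$th ramification groups vanish for all such covers if and only if $c\le p-2$. Moreover, Theorem \ref{TObus} holds for every $p$ without the assumption of $p$-solvability.
\end{corollary}

These results come from an exact comparison with a local invariant. Normalize the valuation of $\CC_p$ by $v(p)=1$. Let $\rho(P)$ be the least $a\geq 0$ such that every \'etale $P$-torsor over the disk $v(t)>0$ is trivial over the disk $v(t)>a$.

\begin{theorem}\label{Tcompare}
Let $P\ne1$ be a finite $p$-group. The supremum of $h_p(f)$, over all three-point covers whose $p$-Sylow subgroup embeds in a direct power of $P$, equals $\rho(P)-1$.
\end{theorem}

\begin{remark}
\begin{enumerate}[(i)]
\item Although $G$ has two generators, $P$ may need arbitrarily many. So the groups $P$ in Theorem \ref{Tmain} have unbounded order and, for $n\ge2$, unbounded class.
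\item Our value of $B(p,n)$, given in \eqref{EB}, depends on the solution of the restricted Burnside problem. Theorem \ref{Tcompare} describes the best value in local terms, but we have computed it only for $p^n=2$, where it is $1$.
\item When $|P|=p$, Theorem \ref{TBW} is stronger than Corollary \ref{Cclass}.
\end{enumerate}
\end{remark}

The central step is Theorem \ref{Tfew}: if $P$ has exponent $q$, then subgroups with $4q$ generators determine $\rho(P)$ up to a factor of $2$. To prove this, we express the failure of torsors to split through a polynomial in their branch points. We then let the branch points collide into $4q$ clusters. The Schwartz--Zippel lemma with multiplicities, of Dvir, Kopparty, Saraf and Sudan \cite{DKSS}, provides a collision at which the polynomial vanishes only to low order. The exponent limits how close the points must come before the torsor behaves like its limit.

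Several other ingredients have known ancestors. Uniform splitting radii for covers of disks go back to Dwork and Robba \cite{DR}. Bounding ramification by lifting approximate solutions is the method of Fontaine \cite{Fo}, which we use in the geometric form of Abbes and Saito \cite{AS}. The normal form in \S\ref{Sdim} is modeled on Wach modules \cite{Wa}. Numbers of the shape $\beta(N)$ occur in the bounds of Caruso and Liu \cite{CL} for torsion semistable representations. Abrashkin \cite{Ab} has computed the largest jump for extensions of exponent $p^n$ and class $c<p$ of a local field containing the $p^n$th roots of unity.

\subsection{Section-by-section summary and walkthrough}
After the background in \S\ref{Sback}, we bound $\rho(P)$ in terms of $N(P)$ in \S\ref{Sdim}. In \S\ref{Sdef} we deform semistable models and deduce that $h_p(f)\le\rho(P)-1$. The reduction to subgroups with few generators occupies \S\ref{Sfew}. In \S\ref{Slower} we construct covers with large conductor, and \S\ref{Sproof} assembles the proofs. Appendix \ref{Aex} contains explicit examples. Neither it nor \S\ref{Slower} is needed for the upper bounds.

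\subsection{Notation and conventions}
We write $C=\CC_p$ and $\OO$ for its valuation ring. We let $W=W(\ol\FF_p)\subset\OO$ and $K_0=W[1/p]$. A bar over an element denotes reduction, and $[x]$ is a Teichm\"uller lift. A statement holds for \emph{general} $x\in\OO$ if it holds outside finitely many residue classes. The disks $v(t)>a$ and $v(t)\ge a$ over $C$ are written $D(a)$ and $D[a]$, and $D=D(0)$. Torsors are finite \'etale and may be disconnected. A cover \emph{splits} if it is a disjoint union of copies of the base.

An embedding $\ol\QQ\hookrightarrow C$ identifies the absolute Galois group $G_{K_0}$ with an inertia group above $p$. It also identifies three-point covers over $\ol\QQ$ with those over $\ol{K_0}$. So $h_p(f)$ is the maximum, over all embeddings, of the infimum of those $u>0$ for which $G_{K_0}^u$ fixes $f$ (cf.\ \cite[Proposition 7.1]{Ob1}). We therefore work over $\ol{K_0}$.

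\section{Background material}\label{Sback}

\subsection{Finite $p$-groups}\label{Sgroups}
Let $I$ be the augmentation ideal of $\FF_p[P]$. The theorems of Jennings and Lazard \cite[Chapters 11, 12]{DDMS} give
\[
P\cap(1+I^j)=\prod_{ip^l\ge j}\gamma_i(P)^{p^l}.
\]
Thus $P$ embeds in the unit group of $\FF_p[P]/I^{N+1}$ when $N(P)\le N$. The number $N(P)$ does not increase on passing to subgroups, quotients or direct powers. Comparing consecutive terms in the definition of $\beta$ gives
\begin{equation}\label{Ebeta}
\beta(N)+1=k+\frac{N}{p^{k-1}(p-1)}\qquad\text{for }p^{k-1}\le N\le p^k.
\end{equation}

\begin{theorem}[Zelmanov \cite{Ze1}, \cite{Ze2}]\label{TZel}
For every $s$ and every prime power $q$, there is a finite $s$-generator group $\mathrm R(s,q)$ of exponent $q$ which has every finite $s$-generator group of exponent dividing $q$ as a quotient.
\end{theorem}

\subsection{Wild ramification}

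\begin{lemma}\label{LEis}
Let $L/K_0$ be a finite Galois extension with conductor $h\geq 0$. Let $E$ be the minimal polynomial of a uniformizer $\pi$.
\begin{enumerate}[(i)]
\item If $\sigma\in\Gal(L/K_0)^u$ and $v(z-\pi)\ge v(\sigma\pi-\pi)$, then $v(E(z))\ge u+1$.
\item If $a\ge h+1$, then $E$ maps an open subdisk of $D$ around $\pi$ isomorphically onto $D(a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $E(z)=\prod_\tau(z-\tau\pi)$. By \cite[IV, \S3, Lemma 3]{Se}, the infimum of $v(E(z))$ on the disk $v(z-\pi)\ge(i+1)v(\pi)$ is $\varphi_{L/K_0}(i)+1$. For (i), take $i=\psi_{L/K_0}(u)$. For (ii), take $i=\psi_{L/K_0}(a-1)$ and note that $\pi$ is the only root of $E$ in the corresponding open disk.
\end{proof}

\subsection{Covers of disks}\label{Sdisks}
\emph{Cauchy's estimate} says that $\sum w_jt^j$ converges on $D(a)$, with valuation at least $\gamma$ there, if and only if $v(w_j)\ge\gamma-aj$ for all $j$.

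For $a>\frac1{p-1}$, the $p^k$th power map takes $1+D[a]$ isomorphically onto $1+D[a+k]$. For $k\ge1$, the series $(1+t)^{1/p^k}$ converges on $D[a]$ if and only if $a>k+\frac1{p-1}$.

The \emph{depth} of an \'etale cover of $D$ is the least $a\ge0$ such that it splits over $D(a)$. So $\rho(P)$ is the supremum of the depths of $P$-torsors. Inducing torsors shows that $\rho(H)\le\rho(P)$ for $H\le P$. In particular, $\rho(P)\ge\frac p{p-1}$ if $P\ne1$. Clearly $\rho(P\times\dots\times P)=\rho(P)$. By rescaling, a $P$-torsor over $D(a)$ splits over $D(a+\rho(P))$.

Let $Y\to\PP^1_C$ be a finite morphism of smooth curves, with $Y$ possibly disconnected. Its \emph{generic depth} $\gd(Y)$ is the infimum of those $a\ge0$ such that $Y$ splits over $x+D(a)$ for general $x$. If $Y$ is \'etale over $D$ and $y$ lies above $0$, then there is a section over $D(a)$ through $y$ if and only if the Taylor series at $y$ of all functions on $Y$ integral over $\OO[t]$ converge on $D(a)$. Indeed, such functions generate the coordinate ring. The same criterion applies in two variables.

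The next lemma is a form of Dwork's transfer principle.

\begin{lemma}\label{Ltransfer}
If $Y$ is \'etale over $D$, then it splits over $D(\gd(Y))$.
\end{lemma}

\begin{proof}
Let $a>\gd(Y)$, let $w$ be integral over $\OO[t]$, and put $w_j=\frac1{j!}d^jw/dt^j$. By Cauchy's estimate, $v(w_j)\ge-aj$ at all points above a general $x$. So the $l$th elementary symmetric function of the conjugates of $w_j$ has Gauss valuation at least $-ajl$. This rational function has no pole in $D$, so its value at $0$ satisfies the same bound. Hence $v(w_j)\ge-aj$ at all points above $0$.
\end{proof}

\section{Splitting of torsors and the dimension series}\label{Sdim}

\begin{prop}\label{Pdim}
If $N(P)\le N$, then $\rho(P)\le\beta(N)+1$.
\end{prop}

We use the tilting equivalence for finite \'etale covers and its compatibility with rational subsets \cite[Theorems 6.3, 7.9, 7.12]{Sc}. The tilt of $C\langle T^{\pm1/p^\infty}\rangle$ is $\mc E=C^\flat\langle T^{\pm1/p^\infty}\rangle$. A compatible system of primitive $p$-power roots of unity gives an automorphism of the former ring over $C\langle T^{\pm1}\rangle$. It tilts to $\tau:T^m\mapsto\epsilon^mT^m$, where $\mu=\epsilon-1\in C^\flat$ has valuation $\frac p{p-1}$. Let $\varphi$ be the Frobenius map, and let $A=\OO_{C^\flat}\langle T^{\pm1}\rangle$. Note that $(\tau-1)A\subset\mu A$.

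\begin{lemma}\label{Lnormal}
Let $j\ge1$, and let $x,y\in\mc E$ be such that $r=(\varphi-1)y-(\tau-1)x$ lies in $\mu^{1-j}A$. Then there is $g\in\mc E$ with
\[
x+(\varphi-1)g\in\mu^{-j}A,\qquad y+(\tau-1)g\in\mu^{(1-j)/p}A.
\]
\end{lemma}

\begin{proof}
Modifying $(x,y)$ by $g$ does not change $r$. The image of $\varphi-1$ contains the constants and the elements of positive Gauss valuation. Modulo this image, a monomial equals its $p$th power. So we may assume that $x$ involves only monomials $T^m$ with $m$ an integer prime to $p$. We show that $g=0$ then works.

Denote coefficients by subscripts, and fix such an $m$. For $i\ne0$ we have
\[
(y_{mp^{i-1}})^p-y_{mp^i}=r_{mp^i},
\]
and $y_{mp^i}\to0$ as $i\to\pm\infty$. For $i<0$ the right side vanishes, which forces $y_{mp^i}=0$ for all $i<0$. For $i\ge0$, descending induction gives $v(y_{mp^i})\ge(1-j)v(\mu)/p$. The same bound holds for $y_0$, since $y_0^p-y_0=r_0$. Finally, $(\epsilon^m-1)x_m=-y_m-r_m$ and $v(\epsilon^m-1)=v(\mu)$, so $v(x_m)\ge-jv(\mu)$.
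\end{proof}

\begin{proof}[Proof of Proposition \ref{Pdim}]
Choose $k$ with $p^{k-1}\le N<p^k$, and a rational number $a$ with
\[
\frac{N}{p^{k-1}(p-1)}<a-k<\frac p{p-1}.
\]
By \eqref{Ebeta} and rescaling, it suffices to show that a $P$-torsor over $D[0]$ splits over $D[a]$. Put $T=1+t$, pull the torsor back to $C\langle T^{\pm1/p^\infty}\rangle$, and tilt. We obtain a $P$-Galois algebra $\mc E'/\mc E$ with an extension of $\tau$ that commutes with $P$.

\emph{Step 1: a normal form.} Let $\Lambda=\FF_p[P]/I^{N+1}$, and write $I$ also for its augmentation ideal. Choose $e\in\mc E'$ of trace $1$, and set $U=\sum_{\gamma\in P}\gamma(e)\otimes\gamma^{-1}$. Then $U\in1+\mc E'\otimes I$ and $\gamma(U)=U\gamma$. So $\Phi=\varphi(U)U^{-1}$ and $\Gamma=\tau(U)U^{-1}$ lie in $1+\mc E\otimes I$, and
\begin{equation}\label{Ecomm}
\varphi(\Gamma)\Phi=\tau(\Phi)\Gamma.
\end{equation}
Put
\[
\mc A=\sum_{j\ge1}\mu^{-j}A\otimes I^j,\qquad \mc B=\sum_{j\ge1}\mu^{(1-j)/p}A\otimes I^j.
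\]
Then $1+\mc A$ is a group, and $\mu\mc A$ contains $\mc B$, $\varphi(\mc B)$ and $(\tau-1)\mc A$.

Suppose that $\Phi=\Phi'+x$ and $\Gamma=\Gamma'+y$, with $\Phi'\in1+\mc A$, $\Gamma'\in1+\mc B$ and $x,y\in\mc E\otimes I^j$. This holds for $j=1$. By \eqref{Ecomm},
\[
(\varphi-1)y-(\tau-1)x\equiv\tau(\Phi')\Gamma'-\varphi(\Gamma')\Phi'\pmod{I^{j+1}},
\]
and the right side lies in $\mu\mc A$. In a basis of $\Lambda$ adapted to the powers of $I$, Lemma \ref{Lnormal} therefore applies to each coordinate of degree $j$. It gives $g\in\mc E\otimes I^j$ such that, after replacing $U$ by $(1+g)U$, our supposition holds for $j+1$. By induction, we may assume that $\Phi\in1+\mc A$.

\emph{Step 2: splitting in characteristic $p$.} Let $V^\flat$ be the rational subset $v(T-1)\ge p^k(a-k)$. On it, $v(T-1)>Nv(\mu)$. Let $\Phi_1$ be the value of $\Phi$ at $T=1$. Solving Artin--Schreier equations degree by degree, we find a constant $U_1\in1+\mc A$ with $\varphi(U_1)=\Phi_1U_1$. The element $\Psi=U_1^{-1}\Phi_1^{-1}\Phi U_1$ lies in $1+(T-1)\mc A$, so the coordinates of $\Psi-1$ are topologically nilpotent on $V^\flat$. Hence
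\[
U'=U_1\Psi^{-1}\varphi(\Psi)^{-1}\varphi^2(\Psi)^{-1}\cdots
\]
converges on $V^\flat$ and satisfies $\varphi(U')=\Phi U'$. Now $U'^{-1}U$ is fixed by $\varphi$, so it is a locally constant $\Lambda^\times$-valued function on the torsor over $V^\flat$. It is $P$-equivariant, and $P$ acts freely on $\Lambda^\times$ by \S\ref{Sgroups}. Thus the torsor splits over $V^\flat$.

\emph{Step 3: return to characteristic $0$.} We have $(T^{1/p^i}-1)^\sharp\equiv T^{1/p^i}-1\pmod p$. So for large $i$, the untilt of $V^\flat$ is given by $v(T^{1/p^i}-1)\ge p^{k-i}(a-k)$. As $a-k<\frac p{p-1}$, this is equivalent to $v(T^{1/p^k}-1)\ge a-k$. As $a-k>\frac1{p-1}$, this locus is the limit of the Kummer covers of $D[a]$ obtained from the $p$-power roots of the convergent series $(1+t)^{1/p^k}$. By \cite[Lemma 7.5]{Sc}, our torsor splits over one of these covers.

If it does not split over $D[a]$, then its components over $D[a]$ are cyclic covers whose unique subcover of degree $p$ is generated by $(1+t)^{1/p^{k+1}}$. The same argument applies to $T=1+ct$, where $c\in\OO$ and $\ol c\notin\FF_p$. By Kummer theory, $(1+ct)(1+t)^{-j}$ is then a $p^{k+1}$st power on $D[a]$ for some integer $j$. But this function is $1+t'$ for a coordinate $t'$ on $D$ vanishing at $0$, and $a<k+1+\frac1{p-1}$. This contradicts \S\ref{Sdisks}.
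\end{proof}

\section{Deformation of semistable models}\label{Sdef}

\subsection{Logarithmic lifts}\label{Slog}
Let $L/K_0$ be finite, with uniformizer $\pi$ whose minimal polynomial is $E$. Let $f:Y\to\PP^1$ be a $G$-cover over $L$ whose $p$-Sylow subgroups embed in a $p$-group $P$. Mark finitely many points of $\PP^1(L)$ with distinct reductions, including all branch points, and mark their preimages in $Y$.

For $L$ large enough, $Y$ has a $G$-equivariant semistable model $\mc Y$ with the following properties (see \cite{Li}, \cite[\S4]{Ob1}). The components of its special fiber are smooth, the quotient $\mc X=\mc Y/G$ is semistable and dominates $\PP^1_{\OO_L}$, and the marked points of both curves extend to disjoint sections of the smooth locus. Give $\mc X$ and $\mc Y$ the log structures defined by the special fiber and these sections. They are log smooth over $\OO_L$, and $f$ extends to a log morphism that is log \'etale on the generic fiber.

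Let $R=\OO_L\langle\lambda\rangle$. Fix an integer $m$ and an element $z\in R$ such that
\begin{equation}\label{Ez}
mv(\pi)\ge\rho(P),\qquad z(0)=\pi,\qquad zR=\pi R,\qquad E(z)\in\pi^{m+1}R.
\end{equation}
Give $R$ the log structure generated by $z$. Let $f_0:Y_0\to X_0$ be the base change of $\mc Y\to\mc X$ along the $W$-algebra map $\OO_L\to R/\pi^{m+1}$ that sends $\pi$ to $z$. A \emph{lift} of an open subscheme of $X_0$ or $Y_0$ is a log smooth $\pi$-adic formal $R$-scheme whose reduction is identified with it. We use the following facts from \cite[\S\S3--4]{Ka}.

\begin{enumerate}[(a)]
\item Affine opens have lifts, unique up to isomorphism. A morphism from an affine open extends to any given lifts of its source and target. The obstructions to lifting globally lie in a coherent $H^2$. In our situation lifts are flat marked semistable curves, with \'etale-local equations $xy=z^i$ at the nodes.
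\item Call a section $t$ of the log structure a \emph{coordinate} if $d\log t$ generates the relative log differentials. Coordinates exist locally. Let $\psi$ be a morphism from an affine lift $\Spf B$ to a lift with coordinate $t$, and let $J\subset\pi B$ be an ideal. Then the log morphisms $\psi'$ congruent to $\psi$ modulo $J$ correspond bijectively to the elements $\xi\in J$, by the rule $\psi'^*t=(1+\xi)\psi^*t$. For any other section $F$ of the log structure of the target, there is a Taylor expansion
\[
\psi'^*F/\psi^*F=1+\sum_{j\ge1}\psi^*(c_j)\xi^j.
\]
The functions $c_j$ depend only on $F$ and $t$. They are also defined over $\OO_L$, and their formation commutes with base change.
\end{enumerate}
Fact (b) expresses that $t$ is a log \'etale map to the affine line with its log structure at the origin. Proper formal curves over $R$ are algebraizable, and we identify them with their algebraizations.

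\begin{prop}\label{Plift}
Let $\mf X$ be a lift of $X_0$ whose fiber at $\lambda=0$ is $\mc X$. There is a finite morphism $\mf Y\to\mf X$ of marked semistable $R$-curves, with an action of $G$ on $\mf Y$ over $\mf X$, that has the following properties.
\begin{enumerate}[(i)]
\item Suppose that $z(\lambda_0)=\sigma\pi$, where $\lambda_0\in\OO_L$ and $\sigma\in\Aut(L/K_0)$, and that the fiber of $\mf X$ at $\lambda_0$ is $\mc X^\sigma$ as a lift. Then the fiber of $\mf Y\to\mf X$ at $\lambda_0$ is equivariantly isomorphic to $\mc Y^\sigma\to\mc X^\sigma$.
\item Over $R[1/p]$, the morphism is a $G$-torsor away from the marked sections.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: divisibilities on $\mc Y$.} Let $\Spf B$ be a small affine open of the completion of $\mc Y$. Choose a coordinate $t$ on it and a coordinate $T$ near its image. Let $c_j\in B$ be the Taylor coefficients of $f^*T$. Then $c_1$ generates the logarithmic different and is invertible in $B[1/p]$. We claim that
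\begin{equation}\label{Ediv}
e:=\pi^m/c_1\in B,\qquad c_je^{j-1}\in c_1B\quad(j\ge1).
\end{equation}
As $B/\pi$ is reduced, it suffices to check the corresponding inequalities at $C$-points $y$ whose specializations avoid a finite set. For such $y$, the residue disk of $y$ is an \'etale Galois cover of the residue disk of $f(y)$. Its group is the generic inertia group of a component of the special fiber, which is a $p$-group \cite[Proposition 2.4.11]{Ra}. In the coordinates $t/t(y)-1$ and $T/T(f(y))-1$, this cover is the map $g:D\to D$ given by $g(\xi)=\sum c_j(y)\xi^j$.

By \eqref{Ez}, $g$ has a section over $D(mv(\pi))$ fixing $0$. This section is injective with derivative $1/c_1(y)$, so its image is $D(v(e(y)))$. Hence $v(e(y))\ge0$. Cauchy's estimate for $g$ on this image gives $v(c_j(y)e(y)^j)\ge mv(\pi)$. This proves \eqref{Ediv}.

The ideals $\pi eB$ glue to a $G$-stable ideal. Let $\Sigma\subset Y_0$ be the closed subscheme defined by its pullback, with the induced log structure.

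\emph{Step 2: local lifts.} Take an affine open of $Y_0$ lying over $\Spf B$, a lift $\Spf B'$ of it, and an extension $f':\Spf B'\to\mf X$ of $f_0$. Lift $t$ and $T$, let $c_j'$ be the resulting Taylor coefficients, and lift the image of $e$ to $e'\in B'$. Then $c_1'e'\equiv z^m\pmod{\pi^{m+1}}$, so $c_1'e'$ is $\pi^m$ times a unit. Consequently
\[
c_j'e'^{j-1}\in c_1'B'+\pi^{m+1}B'=c_1'B'.
\]
The ideal $J=\pi e'B'$ contains $\pi^{m+1}$, so it defines $\Sigma$ in $\Spf B'$.

The map $\xi\mapsto\sum c_j'\xi^j$ is a bijection from $J$ to $\pi^{m+1}B'$. Indeed, on writing $\xi=\pi e'\eta$ and dividing by $\pi c_1'e'$, it becomes
\[
\eta\longmapsto\eta+\sum_{j\ge2}\pi^{j-1}\frac{c_j'e'^{j-1}}{c_1'}\,\eta^j,
\]
which is a bijection of $B'$ by successive approximation. By (b), any other extension of $f_0$ to $\Spf B'$ therefore equals $f'\circ\phi$ for a unique automorphism $\phi$ that induces the identity on $\Sigma$.

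\emph{Step 3: gluing.} By (a) and Step 2, two pairs $(\Spf B',f')$ over the same open are related by a \emph{unique} isomorphism over $\mf X$ that induces the identity on $\Sigma$. So these pairs glue to a formal curve $\mf Y\to\mf X$. This morphism is finite, since it agrees with $f_0$ modulo $\pi$.

Composing the identification of the reduction of such a pair with $\gamma\in G$ gives another such pair. So there is a unique automorphism of $\mf Y$ over $\mf X$ inducing $\gamma$ on $\Sigma$. By uniqueness, these automorphisms form an action of $G$.

Step 2 remains valid after specializing $\lambda$ to $\lambda_0$. In the situation of (i), the affine opens of $\mc Y^\sigma$ provide local pairs, so uniqueness gives (i). Over $R[1/p]$ the functions $c_1'$ are invertible, so the morphism is \'etale away from the marked sections. The base is connected and the fiber at $\lambda=0$ is a torsor, which gives (ii).
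\end{proof}

\subsection{The field of moduli}

\begin{prop}\label{Pupper}
If $f$ is a three-point $G$-cover with $p$-Sylow subgroup $P\ne1$, then $h_p(f)\le\rho(P)-1$.
\end{prop}

\begin{proof}
Let $u>\rho(P)-1$, so that $u>0$. Mark $0$, $1$ and $\infty$. Take $L/K_0$ Galois, as in \S\ref{Slog}, and so ramified that some integer $m$ satisfies $\rho(P)\le mv(\pi)$ and $(m+1)v(\pi)\le u+1$. For $\sigma\in\Gal(L/K_0)^u$, put $z=\pi+(\sigma\pi-\pi)\lambda$. Then \eqref{Ez} holds by Lemma \ref{LEis}(i) and because $u>0$.

Give the rings $W[[Z]]/E^i$ the log structure generated by $Z$. Since coherent $H^2$ vanishes on a relative curve, $\mc X$ lifts compatibly to all of them. Pulling back along $Z\mapsto z$ gives a lift $\mf X$ whose fibers at $\lambda=0$ and $\lambda=1$ are $\mc X$ and $\mc X^\sigma$. Over $R[1/p]$, it is a smooth curve of genus $0$ with three disjoint sections, so it is $(\PP^1;0,1,\infty)$.

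Proposition \ref{Plift} now gives a family of $G$-torsors on $\PP^1\setminus\{0,1,\infty\}$ over the geometrically connected scheme $\Spec R[1/p]$. It has $f$ and $f^\sigma$ as fibers. In characteristic $0$, the geometric isomorphism class is constant in such a family \cite[XIII, 2.9 and 4.6]{SGA}. Hence $\sigma$ fixes $f$.
\end{proof}

\section{Reduction to subgroups with few generators}\label{Sfew}

In this section, $P\neq 1$ is a finite $p$-group of exponent dividing $q$, and $\rho=\rho(P)$. This is finite by Proposition \ref{Pdim}. Let $\rho_s$ be the maximum of $\rho(H)$ over the subgroups $H\le P$ with at most $s$ generators.

\begin{theorem}\label{Tfew}
For every integer $s>2q$ we have $(1-2q/s)\,\rho\le\rho_s$.
\end{theorem}

\subsection{Hurwitz spaces}
Let $\Conf\subset\Aff^r_C$ be the space of tuples $b=(b_1,\dots,b_r)$ with distinct entries. On the $t$-line put $x=1/t$, and let $U_b\subset\PP^1$ be the complement of the points $x=b_i$.

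A $P$-torsor over $U_b$ with a chosen point above $t=0$ has no automorphisms. By local constancy in characteristic $0$ \cite[XIII, 2.9]{SGA}, these objects have a fine moduli space $\mc H$, finite \'etale over $\Conf$. After fixing an isomorphism $C\cong\CC$, it is the covering space with fibers $\Hom(\pi_1(U_b,t=0),P)$ and the usual braid monodromy.

If $b\in\Conf\cap\,\OO^r$, then $D\subset U_b$. In that case, let $M(b)$ be the largest depth over $D$ of a $P$-torsor on $U_b$.

\begin{lemma}\label{LHur}
Let $b(\lambda)\in\OO[\lambda]^r$ have coefficients algebraic over $K_0$. Suppose that the $b_i(0)$ have distinct reductions, and that each $b_i(\lambda)-b_i(0)$ has Gauss valuation greater than $\rho$. Then the pullback of $\mc H$ to the disk $v(\lambda)\ge0$ splits.
\end{lemma}

\begin{proof}
Given a point of $\mc H$ above $b(0)$, let $f$ be the pointed component of the corresponding torsor. Mark the points $x=b_i(0)$ and $x=\infty$. Apply \S\ref{Slog} with $z=\pi$, choosing $L$ and $m$ so that $mv(\pi)\ge\rho$ and $b(\lambda)\equiv b(0)\pmod{\pi^{m+1}}$.

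Cover the special fiber of $\PP^1$ by the complement $V_0$ of the points $\ol{b_i(0)}$ and by neighborhoods $V_i$ of these points. Choose $V_i$ so that $V_i\setminus\{\ol{b_i(0)}\}$ contains no marked point and $\mc X\to\PP^1$ is an isomorphism over it. Take the formal part of $\mc X_R$ above each $V_i$. For $i\geq 1$, compose its map to $\PP^1_R$ with the translation $x\mapsto x+b_i(\lambda)-b_i(0)$. The translations are trivial modulo $\pi^{m+1}$, so these pieces glue over $\PP^1_R$ to a lift $\mf X$. Its generic fiber is $\PP^1$ marked at the $b_i(\lambda)$ and $\infty$.

Proposition \ref{Plift} extends $f$, with its chosen point, to this family. Inducing to $P$ gives a section of $\mc H$ through the given point.
\end{proof}

\subsection{A polynomial that detects the depth}

\begin{lemma}\label{Lextend}
Every $P$-torsor over $D[0]$ is the restriction of a torsor over $U_b$, for some $r$ and some $b$ with all $v(b_i)>0$.
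\end{lemma}

\begin{proof}
We use induction on $|P|$. Let $Z\le P$ be central of order $p$, and view the torsor as a homomorphism $\phi:\pi_1(D[0],0)\to P$. Modulo $Z$, it extends to some $U_b$. As $\pi_1(U_b)$ is free, this extension lifts to $P$. The restriction of the lift differs from $\phi$ by a character with values in $Z$.

Since $D[0]$ has trivial Picard group, this character is given by the $p$th root of a unit of $C\langle t\rangle$. Up to a $p$th power, we may replace the unit by a polynomial close to it. Adding the zeros of this polynomial and $t=\infty$ to the branch locus extends the character, and hence $\phi$.
\end{proof}

\begin{prop}\label{Ppoly}
Let $0<a<\rho$. There are $r,d\geq 1$ and a polynomial $Q\in C[b_1,\dots,b_r]$ of degree at most $d$ and Gauss valuation less than $-ad$, such that
\[
v(Q(b))\ge-d\,M(b)\qquad\text{for all }b\in\Conf\cap\,\OO^r.
\]
\end{prop}

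\begin{proof}
Choose $a'$ with $a<a'<\rho$. By rescaling and Lemma \ref{Lextend}, there is a point $h_0\in\mc H$, lying over a point of $\OO^r$, whose torsor does not split over $D(a')$. So some regular function on this torsor has a Taylor series at the chosen point that does not converge on $D(a')$.

Extend this function to the universal torsor over the affine locus $t\ne\infty$. Multiply it by a power of $p\prod_{i<j}(b_i-b_j)\prod_i(1-b_it)$ to obtain a function $w$ integral over $\OO[b,t]$. Its expansion along the chosen section is $\sum w_jt^j$, with each $w_j$ regular on $\mc H$. At $h_0$ the multiplier is invertible on $D$, so $v(w_j(h_0))<-a'j$ for infinitely many $j$.

Let $Q_{j,l}$ be the $l$th elementary symmetric function of the values of $w_j$ on the fibers of $\mc H\to\Conf$. We bound its degree using the complex absolute value given by $C\cong\CC$. Put $\|b\|=1+\max|b_i|$. The integral equation for $w$ gives a constant $A$ and an integer $m\geq 0$ with $|w|\le A\|b\|^m$ for $|t|\le1$. Every torsor over $U_b$ is trivial on the complex disk $|t|\le\|b\|^{-1}$. The complex Cauchy inequality therefore gives $|w_j|\le A\|b\|^{m+j}$. Hence the regular function $Q_{j,l}$ on $\Conf$ is a polynomial of degree at most $l(m+j)$.

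On the other hand, the $p$-adic Cauchy estimate gives $v(Q_{j,l}(b))\ge-ljM(b)$ for $b\in\Conf\cap\,\OO^r$. Choose a large $j$ with $v(w_j(h_0))<-a(m+j)$. Then for some $l\geq 1$, the value of $Q_{j,l}$ at the image of $h_0$ has valuation less than $-al(m+j)$. Take $Q=Q_{j,l}$ and $d=l(m+j)$.
\end{proof}

\subsection{Colliding branch points}
Fix a set $S\subset W$ of $s$ elements with distinct reductions. The exponent enters through the following lemma.

\begin{lemma}\label{Lcollide}
Let $b^0\in S^r$, and let $c\in W^r$ have entries with distinct reductions. Put $b(\lambda)=b^0+\lambda^qc$. Then $M(b(\lambda))\le\rho_s$ for all nonzero $\lambda\in D(2\rho)$.
\end{lemma}

\begin{proof}
Note that $b(\lambda)\in\Conf$ for all nonzero $\lambda\in D$. Let $\Omega\subset\Aff^1_\lambda\times\PP^1_t$ be the complement of the curves $x=b_i(\lambda)$ and of the fibers over those $\lambda\ne0$ with $b(\lambda)\notin\Conf$. It contains $D\times D$. Let $\mc H'$ and $\mc T$ be the normalizations of the $\lambda$-line and of $\Omega$ in the pullbacks of $\mc H$ and of the universal torsor, respectively.

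We first show that both are \'etale along $\lambda=0$, working over $\CC$. For small $\lambda$, the points $b_i(\lambda)$ form clusters around the elements of $S$. As $\lambda$ goes once around $0$, each cluster rotates rigidly through $q$ full turns. This conjugates each standard generator of $\pi_1(U_{b(\lambda)})$ by the $q$th power of a loop enclosing its cluster. Since $q$ kills $P$, the monodromy of $\mc H'$ around $0$ is trivial. The restriction of $\mc T$ to $t=0$, $\lambda\neq 0$ is given by $\mc H'\times P$, so the monodromy of $\mc T$ around the divisor $\lambda=0$ is trivial too. Thus $\mc H'$ is \'etale over $D$, and $\mc T$ is \'etale over $\Omega$ and a $P$-torsor over $\mc H'\times_{\Aff^1}\Omega$.

For general $\lambda$, the $b_i(\lambda)$ have distinct reductions. So Lemma \ref{LHur} gives $\gd(\mc H')\le\rho$, and $\mc H'$ splits over $D(\rho)$ by Lemma \ref{Ltransfer}. Over $D(\rho)\times D$, the cover $\mc T$ is therefore a disjoint union of $P$-torsors. It follows that $\mc T$ splits over $D(2\rho)\times\{t\}$ for every $t\in D$.

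The fiber of $\mc T$ at $\lambda=0$ is a union of $P$-torsors on the complement of at most $s$ points of $\PP^1$. Their monodromy groups have at most $s$ generators, so $\mc T$ splits over $\{0\}\times D(\rho_s)$.

Let $w$ be a function on $\mc T$ integral over $\OO[\lambda,t]$. Expand it as $\sum w_i(t)\lambda^i$ along a section over $\{0\}\times D(\rho_s)$. The $w_i$ are analytic on $D(\rho_s)$, and Cauchy's estimate in $\lambda$ gives $v(w_i(t))\ge-2\rho i$ for every such $t$. So the series converges on $D(2\rho)\times D(\rho_s)$. Hence $\mc T$ splits over this product, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tfew}]
Let $0<a<\rho$, and take $Q$ and $d$ from Proposition \ref{Ppoly}. Write $Q=\kappa Q_0$, where $Q_0$ has Gauss valuation $0$ and $v(\kappa)<-ad$.

By \cite[\S2]{DKSS}, if a nonzero polynomial in $r$ variables over a field has degree at most $d$, then the sum of its multiplicities at the points of a grid $\ol S^{\,r}$ is at most $d|\ol S|^{r-1}$. So there is $b^0\in S^r$ at whose reduction $\ol Q_0$ has multiplicity $\nu\le d/s$. Choose $c\in W^r$, with entries of distinct reductions, such that the leading form of $\ol Q_0$ at this point does not vanish at $\ol c$. Then the coefficient of $\lambda^{q\nu}$ in $Q_0(b^0+\lambda^qc)$ is a unit.

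By Lemma \ref{Lcollide} and continuity, $v(Q(b^0+\lambda^qc))\ge-d\rho_s$ on $D(2\rho)$. Cauchy's estimate for the coefficient of $\lambda^{q\nu}$ gives
\[
-ad>v(\kappa)\ge-d\rho_s-2\rho q\nu\ge-d\Big(\rho_s+\frac{2q}{s}\rho\Big).
\]
Thus $a<\rho_s+2q\rho/s$. Now let $a$ tend to $\rho$.
\end{proof}

\section{Covers with large conductor}\label{Slower}

We show that the generic depth of a cover is visible in the ramification of its fibers. We then place suitable fibers inside fields of moduli.

\begin{lemma}\label{Lfiber}
Let $Y\to\PP^1$ be a branched cover defined over $K_0$, and let $1\le a<\gd(Y)$. There is an integer $j$ with the following property for all but finitely many $\ol x\in\ol\FF_p$. Among any $j+1$ lifts $x\in W$ of $\ol x$ that are distinct modulo $p^2$, there is one for which the splitting field of the fiber $Y_x$ has conductor greater than $a-1$.
\end{lemma}

\begin{proof}
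\emph{Step 1: an ambient space.} Let $\mc Y$ be the normalization of $\Aff^1_W$ in $Y$. At each generic point of its special fiber, choose a uniformizer and a lift of a separating variable of the residue field. These define a map to $\Aff^2_W$ that is unramified at that point. An unramified map is locally a closed immersion followed by an \'etale map. So a regular neighborhood of the point is a hypersurface $F=0$ in a smooth affine $W$-scheme of relative dimension $2$. Shrink these neighborhoods so that their special fibers are disjoint. Let $\mc S$ be the disjoint union of the ambient schemes, and extend $t$ to a function on $\mc S$.

Let $U$ be the complement in $D[0]$ of finitely many residue classes, and let $A$ be its preimage in $Y_C$. We choose $U$ so that $A\to U$ is \'etale and $A$ specializes into the chosen neighborhoods. Then $(t,F)$ is a system of \'etale coordinates on $\mc S_C$ along $A$. Each function $w$ in a fixed finite set of generators of the $W$-algebra of $\mc S$ has an expansion
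\begin{equation}\label{Eexp}
w=\sum_{i,l}w_{il}(y)\,(t-t(y))^iF^l
\end{equation}
at $y\in A$, with $w_{il}$ analytic on $A$.

\emph{Step 2: a binary form.} Since $a<\gd(Y)$, the inequalities $v(w_{il})\ge-a(i+l)$ cannot all hold on $A$. Let $j\geq 1$ be the least value of $i+l$ for which one fails, and fix a corresponding $w$. Write
\[
\sum_{i+l=j}w_{il}(y)X_1^iX_2^l=\kappa\,\Xi_y(X_1,X_2),
\]
where $\kappa\in C$ is chosen so that the largest supremum norm of a coefficient of $\Xi$ is $1$. Then $v(\kappa)<-aj$.

Consider the characteristic polynomials over $U$ of the coefficients of $\Xi$. Their reductions show that $\ol\Xi_y$ takes finitely many values above each residue disk. They also show that, for all but finitely many $\ol x$, one of the values above the residue disk of $\ol x$ is nonzero. For such $\ol x$, there is thus a connected component $A'$ of the preimage of this disk on which $\ol\Xi_y$ is a constant nonzero form $\ol\Xi$. The component $A'$ surjects onto the disk, and its points have a common specialization $\ol y$ in $\mc S$. Since $\mc Y$ is regular at $\ol y$, the function $F$ is not in the square of the maximal ideal. So $\ol y$ has a lift $y_0\in\mc S(W)$ with $v(F(y_0))=1$.

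The $j+1$ given lifts $x$ yield distinct reductions of $(t(y_0)-x)/F(y_0)$. Choose $x$ so that $\ol\Xi(X_1,1)$ does not vanish at this reduction, and choose $y\in A'$ above $x$.

\emph{Step 3: the conductor.} Let $L$ be the splitting field of $Y_x$, with $\pi$ and $E$ as in Lemma \ref{LEis}. Using formal coordinates on $\mc S$ centered at $y_0$, we find $\tilde y\in\mc S(W[[Z]])$ with $\tilde y(0)=y_0$ and $\tilde y(\pi)=y$. Then
\[
t(\tilde y)-x=Ec_1,\qquad F(\tilde y)=Ec_2,\qquad c_1,c_2\in W[[Z]].
\]
Here $c_2$ is a unit and $c_1(0)/c_2(0)=(t(y_0)-x)/F(y_0)$. So $\Xi_y(c_1(\pi),c_2(\pi))$ is a unit.

Suppose that $L/K_0$ has conductor at most $a-1$. By Lemma \ref{LEis}(ii), we can view $w(\tilde y)$, $c_1$ and $c_2$ as analytic functions of $E\in D(a)$, with nonnegative valuation. Substitute them into \eqref{Eexp}, and compare coefficients of $E^j$. By Cauchy's estimate and the minimality of $j$, the left side and the terms with $i+l<j$ contribute elements of valuation at least $-aj$. The terms with $i+l=j$ contribute $\kappa\,\Xi_y(c_1(\pi),c_2(\pi))$, which has smaller valuation. This is a contradiction.
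\end{proof}

\begin{prop}\label{Plower}
Let $Y\to\PP^1$ be a Galois cover whose group embeds in the $p$-group $P$, branched only at roots of unity of order prime to $p$. Suppose that $\gd(Y)>1$. Then there is a three-point cover $f$, whose $p$-Sylow subgroup embeds in a power of $P$, with $h_p(f)\ge\gd(Y)-1$.
\end{prop}

\begin{proof}
Replace $Y$ by the compositum of its $G_{K_0}$-conjugates. Its group then embeds in a power of $P$, and $\gd(Y)$ does not decrease. Expand the functions on $Y$ at a point $y_*$ above $t=0$, and let $G_{K_0}$ act on the coefficients. This gives a model over $K_0$ in which $y_*$ is rational.

\emph{Step 1: choosing a fiber.} The splitting fields of the fibers have bounded degree, so their conductors lie in a discrete set. Choose $a\ge1$ less than $\gd(Y)$, and so close to it that any such conductor greater than $a-1$ is at least $\gd(Y)-1$. Take $j$ from Lemma \ref{Lfiber}.

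Choose $j+1$ positive integers $m$, prime to $p$, such that all branch points are $m$th roots of unity. For general $\ol x$, let $x_m\in W$ be the $m$th root of $1-[1-\ol x^m]$ that lifts $\ol x$. The addition law for Witt vectors gives
\[
x_m\equiv[\ol x]\big(1+p[\delta_m(\ol x)^{1/p}]\big)\pmod{p^2},\qquad \delta_m(X)=\frac{\gamma(X^m)}{mX^{mp}},
\]
where $\gamma(X)$ is the reduction of $(1-X^p-(1-X)^p)/p$. As $\delta_m$ has a pole of order $m(p-1)$ at $0$, these rational functions are distinct. So for general $\ol x$, the $x_m$ are distinct modulo $p^2$. By Lemma \ref{Lfiber}, for some $x=x_m$ the splitting field $L$ of $Y_x$ has conductor at least $\gd(Y)-1$.

\emph{Step 2: the three-point cover.} The element $1-x^m$ is a root of unity of some order $m'$ prime to $p$. The map $\theta=(1-t^m)^{m'}$ is branched only over $\{0,1,\infty\}$, and its monodromy group has order prime to $p$. It sends $0$, $1$, $\infty$, $x$ and the branch points of $Y$ into $\{0,1,\infty\}$.

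Call the points of $Y$ above $\theta=0,1,\infty$ \emph{cusps}. Fix a prime $\ell\ne p$. For each pair of cusps, choose a $\ZZ/\ell$-cover of $Y_{\ol{K_0}}$ branched exactly at that pair. Let $f$ be the Galois closure over the $\theta$-line of the compositum of these covers. It is a three-point cover. Its group $G$ has a normal series whose factors are a prime-to-$p$ group, a subgroup of a power of $P$, and an $\ell$-group. So its $p$-Sylow subgroup is as required.

Suppose that $\sigma\in G_{K_0}$ fixes $f$. Then $\sigma$ extends to an automorphism $\tilde\sigma$ of the function field of $f$ that fixes $\theta$ and commutes with $G$. So $\tilde\sigma$ preserves every intermediate field. It therefore preserves every pair of cusps. As there are at least three cusps, it fixes each one. In particular, it fixes the places $t=0,1,\infty$ of $\ol{K_0}(t)$, and hence fixes $t$.

On $Y$, the automorphism $\tilde\sigma$ differs from the action of $\sigma$ on our $K_0$-model by a deck transformation. This deck transformation fixes the unramified point $y_*$, so it is trivial. Thus $\sigma$ fixes $Y_x$ pointwise. Hence the field of moduli of $f$ relative to $K_0$ contains $L$.
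\end{proof}

\section{Proofs of the main theorems}\label{Sproof}

By Theorem \ref{TBW}, we may assume throughout that $P\neq 1$.

\begin{proof}[Proof of Theorem \ref{Tcompare}]
The upper bound follows from Proposition \ref{Pupper} and \S\ref{Sdisks}. For the lower bound, let $1\le a<\rho(P)$, and take $Q$ from Proposition \ref{Ppoly}. Choose a tuple $b$ of distinct nonzero Teichm\"uller lifts at which $Q$ attains its Gauss valuation. Then $M(b)>a$. A component $Y$ of a torsor on $U_b$ of depth $M(b)$ has $\gd(Y)>a$, by Lemma \ref{Ltransfer}. Proposition \ref{Plower} gives a cover with $h_p(f)>a-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tmain}]
Let $q=p^n$ and $s=4q$. By Theorem \ref{TZel}, every subgroup of $P$ with at most $s$ generators is a quotient of $\mathrm R(s,q)$. Proposition \ref{Pdim} gives $\rho_s\le\beta(N(\mathrm R(s,q)))+1$, and Theorem \ref{Tfew} gives $\rho(P)\le2\rho_s$. By Proposition \ref{Pupper}, we may take
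\begin{equation}\label{EB}
B(p,n)=2\beta\big(N(\mathrm R(4p^n,p^n))\big)+1.
\end{equation}
The lower bound $2n-1$ follows from Theorem \ref{Tcompare} and Proposition \ref{P2n}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tsharp}]
The inequality follows from Propositions \ref{Pdim} and \ref{Pupper}. Example \ref{ExN} gives a cover of generic depth $\beta(N)+1$, unramified outside $\{0,1,\infty\}$, whose group $P$ is a $p$-group with $N(P)\le N$. An element of $\mathrm{PGL}_2(W)$ moves these three points to roots of unity of order prime to $p$, and does not change the generic depth. Now apply Proposition \ref{Plower}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cclass}]
We have $N(P)\le cp^{n-1}$. Taking $k=n-1$ in the definition of $\beta$ gives the inequality. For $c\le p-1$, sharpness follows as in the previous proof, using Example \ref{Exc}. The bound is less than $n$ for $c\le p-2$, and equals $n$ for $c=p-1$.

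For odd $p$, the case $c=1$ covers all groups with cyclic $p$-Sylow subgroup. A group with cyclic $2$-Sylow subgroup has a normal $2$-complement by Burnside's theorem, so it is already covered by Theorem \ref{TObus}.
\end{proof}

\appendix

\section{Explicit covers of large depth}\label{Aex}

The covers below are of polylogarithmic type, as in \cite{De}. We first recall the standard computation of a small radius of convergence.

\begin{lemma}\label{Lradius}
Let $k\ge0$, $e\ge1$ and $g\in C(u)^\times$. Suppose that $\omega=p^{-e}g'/g$ has Gauss valuation $-\gamma<0$, and put $\delta=k+\gamma+\frac1{p-1}$. Consider the cover of the $t$-line given by $u^{p^k}=t$ and $y^{p^e}=g(u)$. For general $x$, each branch of $u$ converges on $x+D[\delta]$, while each branch of $y$ converges on $x+D(\delta)$ but not on $x+D[\delta]$.
\end{lemma}

\begin{proof}
By \S\ref{Sdisks}, a branch of $u$ identifies $x+D[\delta]$ with a disk $u_0+D[\gamma+\frac1{p-1}]$. Write $d^jy/du^j=\omega_jy$, so that $\omega_{j+1}=\omega_j'+\omega\omega_j$. Then $\omega_j-\omega^j$ has Gauss valuation at least $-(j-1)\gamma$. If the residue class of $u_0$ contains no zero or pole of $\omega$, the $j$th Taylor coefficient of $y/y(u_0)$ therefore has valuation $-j\gamma-v(j!)$. Finally, $\frac j{p-1}-v(j!)$ is nonnegative and does not tend to infinity.
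\end{proof}

Let $\zeta$ be a primitive $p^k$th root of unity. For $\alpha=\sum\alpha_jX^j\in\ZZ[X]$ and $b\in W^\times$, put $g_{\alpha,b}=\prod_j(1-b\zeta^ju)^{\alpha_j}$. Then
\begin{equation}\label{Edlog}
u\,g_{\alpha,b}'/g_{\alpha,b}=-\sum_{m\ge1}\alpha(\zeta^m)b^mu^m.
\end{equation}
This function has no pole in $D$, so its Gauss valuation is $\min_mv(\alpha(\zeta^m))$.

Adjoin to $C(t)$ the element $u$ and the $p^e$th roots of finitely many $g_{\alpha,b}$, and take the Galois closure. The group is $P=M\rtimes\langle\sigma\rangle$, where $M$ is abelian and killed by $p^e$, and $\sigma$ is a generator of inertia above $t=0$, of order $p^k$. By Kummer theory, $(\sigma-1)^c$ kills $M$ whenever $(X-1)^c\alpha\in(p^e,X^{p^k}-1)$. Also, $\gamma_i(P)=(\sigma-1)^{i-1}M$ for $i\ge2$. If only $b=1$ is used, the cover is unramified outside $\{0,1,\infty\}$.

\begin{example}\label{ExN}
Given $N\ge1$, choose $k\geq 0$ with $p^{k-1}<N\le p^k$. Take $e=1$ and $\alpha=(X-1)^{p^k-N}$. Then $p$ and $(\sigma-1)^N$ kill $M$. The group $P$ has exponent dividing $p^{k+1}$. If $N<p^k$, its exponent divides $p^k$, because the $p^k$th power of $(m,\sigma^i)$ is $(\sigma^i-1)^{p^k-1}m$. Hence $N(P)\le N$.

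The least valuation in \eqref{Edlog} occurs at $m=1$, so
\[
\gamma=1-\frac{p^k-N}{p^{k-1}(p-1)}=\frac{N-p^{k-1}}{p^{k-1}(p-1)}>0.
\]
By Lemma \ref{Lradius} and \eqref{Ebeta}, the generic depth is $\beta(N)+1$.
\end{example}

\begin{example}\label{Exc}
Let $1\le c\le p-1$. We give a cover of generic depth at least $n+\frac c{p-1}$ whose group has exponent dividing $p^n$ and class at most $c$. For $c=1$, take $y^{p^n}=t$.

For $c\ge2$, take $k=e=n$ and $\alpha=\sum_{0\le j<p^n}j^{c-1}X^j$. The function $j\mapsto j^{c-1}$ on $\ZZ/p^n$ has vanishing $c$th difference, so $(\sigma-1)^c$ kills $M$. Thus $P$ has class at most $c$. The $p^n$th power of $(m,\sigma^i)$ is $\sum_{l<c}\binom{p^n}{l+1}(\sigma^i-1)^lm$, which vanishes because $c<p$.

Put $\vartheta=X\,d/dX$, so that $\alpha=\vartheta^{c-1}\big((X^{p^n}-1)/(X-1)\big)$. At a primitive $p$th root of unity, $\vartheta^i(X^{p^n}-1)$ equals $0$ for $i=0$ and $p^{ni}$ for $i\ge1$. At the same point, $\vartheta^l(1/(X-1))$ has valuation $-\frac{l+1}{p-1}$ for $l<p$. By the Leibniz rule, $\alpha$ has valuation $n-\frac{c-1}{p-1}$ there. So $\gamma\ge\frac{c-1}{p-1}$, and Lemma \ref{Lradius} gives the claim.
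\end{example}

\begin{prop}\label{P2n}
The supremum of $\rho(P)$ over finite groups of exponent dividing $p^n$ is at least $2n$.
\end{prop}

\begin{proof}
Use Example \ref{ExN} with $N=p-1$, so that the group has exponent $p$ and $\delta=2$. Take elements $b_1,\dots,b_h$ whose reductions are linearly independent over $\FF_p$. By the term $m=1$ of \eqref{Edlog}, all nontrivial products $\prod g_{\alpha,b_i}^{m_i}$ with $0\le m_i<p$ have the same $\gamma$. By Lemma \ref{Lradius}, for general $x$ the cover splits over $x+D(2)$, and its components over $x+D[2]$ have degree $d\ge p^h$.

By semistable reduction, the components over a general residue disk are open disks. We thus get an \'etale Galois cover $g=\sum_{j\ge1}g_j\xi^j:D\to D$ with group of exponent $p$. Let $D[\iota]$ be the component of $g^{-1}(D[2])$ containing $0$. The map $g$ has degree $d$ on $D[\iota]$ and is injective on $D(\iota)$. Its Newton polygon gives
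\[
v(g_1)+\iota=2=v(g_d)+d\iota.
\]
As $v(g_d)\ge0$, we obtain $v(g_1)\ge2-2p^{-h}$.

The monodromy group of the $n$-fold iterate of $g$ embeds in an $n$-fold wreath product of groups of exponent $p$. So it has exponent dividing $p^n$. If the iterate splits over $D(a)$, then its section through $0$ has derivative $g_1^{-n}$, and Cauchy's estimate gives $a\ge n(2-2p^{-h})$. Now let $h$ tend to infinity.
\end{proof}

\end{document}
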